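\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Fp}{\mathbb F_p}\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathbb G}\newcommand{\TT}{\mathbb T}\newcommand{\bS}{\mathbb S}
\newcommand{\Af}{\mathbb A_{\mathrm f}}\newcommand{\Kf}{K_{\mathrm f}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\bs}{\backslash}\newcommand{\SO}{\mathrm{SO}}\newcommand{\eps}{\epsilon}
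\newcommand{\norm}[1]{\lVert #1\rVert}\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\den}{den}

\begin{document}

\title[Arithmetic QUE for products of hyperbolic $n$-spaces]{Arithmetic quantum unique ergodicity for products of hyperbolic $n$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hecke--Maass forms equidistribute on irreducible congruence quotients of $(\HH^n)^r$ for every $n\ge4$, whether compact or not. The only lattices left out are those of triality type in dimension $7$. A commutator identity for Kneser's neighbour operator excludes concentration on totally geodesic submanifolds, however large their stabilizers. A companion identity excludes escape of mass.
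\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
Let $n\ge4$, $r\ge1$ and $N=n+1$. Realize hyperbolic $n$-space $\HH^n$ as a sheet of the hyperboloid $\ip xx=-1$ in $\R^{n,1}$, and put
\[
S=(\HH^n)^r,\qquad G=\SO^0(n,1)^r .
\]
Let $\Gamma<G$ be an irreducible congruence lattice. When $n=7$, assume that it is not of triality type. The lattices and their Hecke operators are described precisely in Section~\ref{sec:notation}. Give $Y=\Gamma\bs S$ its Riemannian probability measure $d\vol$, and for $\psi\in L^2(Y)$ of norm one write $\mu_\psi=|\psi|^2d\vol$. A \emph{Hecke--Maass form} is a joint eigenfunction in $L^2(Y)$ of the Hecke operators and of the Laplacians of the $r$ factors.

\begin{thm}\label{thm:que}
If $\psi_j$ are Hecke--Maass forms on $Y$ of norm one whose Laplace eigenvalues tend to infinity, then $\mu_{\psi_j}\to d\vol$ in the weak-$*$ topology.
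\end{thm}

Shem-Tov and Silberman \cite{SS1} proved this for products of copies of $\HH^2$ and $\HH^3$. Any other product of real hyperbolic spaces that admits an irreducible lattice has the form $(\HH^n)^r$. The two results together therefore cover all products of real hyperbolic spaces, apart from the triality lattices, which our argument does not treat.

We derive Theorem~\ref{thm:que} from two estimates that are uniform in the eigenfunction. Say that a vector or matrix over a number field has \emph{size at most $D$} if its entries have a common denominator in $\{1,\dots,\lfloor D\rfloor\}$ and all their Galois conjugates have absolute value at most $D$. Write $x_1\in\HH^n$ for the first coordinate of $x\in S$.

\begin{thm}\label{thm:tubes}
For each number field $E\subset\R$ there is $c>0$ with the following property. Given a compact set $\Omega\subset S$ and $D\ge2$, let $\Omega(D)$ consist of those $x\in\Omega$ for which $|\ip a{x_1}|\le D^{-c}$ for some non-zero $a\in E^N$ of size at most $D$. Then every cuspidal Hecke--Maass form $\psi$ of norm one satisfies
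\[
\mu_\psi\bigl(\Gamma\,\Omega(D)\bigr)\ll_{E,\Omega}D^{-1}.
\]
\end{thm}

In particular, let $W\subsetneq\R^{n,1}$ be a subspace defined over a number field. Then the $\eps$-neighbourhood of a bounded piece of $(W\cap\HH^n)\times(\HH^n)^{r-1}$ has mass $O(\eps^{1/c})$. Cuspidality is no restriction when $Y$ is compact. When $Y$ is not compact, let $\hgt$ be the height in the cusps (see \S\ref{sec:cusps}).

\begin{thm}\label{thm:cusp}
Every cuspidal Hecke--Maass form $\psi$ of norm one satisfies
\[
\mu_\psi\{y\in Y:\hgt(y)\ge D\}\ll D^{-1/13}\qquad(D\ge1).
\]
\end{thm}

\subsection{Context: arithmetic QUE on hyperbolic manifolds}
The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts equidistribution of Laplace eigenfunctions on compact manifolds of negative curvature. Its arithmetic form (AQUE) concerns Hecke--Maass forms on congruence quotients. For surfaces it is a theorem of Lindenstrauss \cite{Li}, which uses the entropy bound of Bourgain and Lindenstrauss \cite{BL} and was completed in the non-compact case by Soundararajan \cite{So}. Dimension $3$ was settled in \cite{SS1}, with non-escape of mass supplied by Zaman \cite{Za}.

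In dimension $4$ there are three partial results, each for a specific lattice over $\Q$. Shem-Tov and Silberman \cite{SS2} showed that a limit measure is a combination of the volume and of the uniform measures on totally geodesic hypersurfaces. De Faveri and Shem-Tov \cite{dFS1} proved non-escape of mass; for their lattice the exponent is better than that of Theorem~\ref{thm:cusp}. The same authors \cite{dFS2} excluded the hypersurfaces, and so proved AQUE, for the sparse family of Pitale lifts. They also mention work in progress with Marshall aimed at arbitrary forms in dimension $4$. Theorem~\ref{thm:que} answers \cite[Question~1]{dFS2} in the negative. For $n\ge5$ we know of no earlier proof of AQUE, or of non-escape of mass.

\subsection{Discussion}
The outline of the proof of Theorem~\ref{thm:que} is that of \cite{Li}, in the form it takes in \cite{SS1,SS2}.
\begin{enumerate}
\item A limit of the $\mu_{\psi_j}$ is a probability measure, by Theorem~\ref{thm:cusp}.
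\item By \cite{SV1,Si} it lifts to a measure $\mu$ on $\Gamma\bs G$ which is invariant under the geodesic flow of one factor and is again a limit of Hecke eigenfunctions.
\item We check the hypotheses of the rigidity theorem of Einsiedler and Lindenstrauss \cite{EL}. Two of them, positive entropy and finiteness of stabilizers, rely on Theorem~\ref{thm:tubes}.
\item The components of $\mu$ other than Haar measure then lie over countably many totally geodesic submanifolds, and Theorem~\ref{thm:tubes} removes them.
\end{enumerate}

The obstacle in higher dimensions has been the size of the stabilizers. Let $T_p$ be the Hecke operator that sums over Kneser's $p$-neighbours. It has degree $d\asymp p^{N-2}$, and a typical eigenvalue has size $\sqrt d$. But about $p^{N-3}$ of the neighbours of a point on a totally geodesic hypersurface lie on the Hecke translates that run along the same hypersurface, and $p^{N-3}$ is much larger than $\sqrt d$ once $N\ge5$. Amplification as in \cite{SV2,Mar,SS2} needs the eigenvalue to beat the number of such returns. For large $n$ the same problem affects the stabilizer of a single geodesic, and hence the entropy bound.

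\subsection{Sketch of the proofs of Theorems~\ref{thm:tubes} and~\ref{thm:cusp}}
Instead of counting the returns we make them cancel. A totally geodesic submanifold is fixed by a reflection $\theta$. Call a self-dual $p$-adic lattice \emph{split} if $\theta$ preserves it. The returns are the steps between split lattices. Let $C$ be the part of $T_p$ that leaves the split lattices in a generic direction. For $u$ supported on split lattices we prove
\[
[T_p,C]u=d_0u+Ru,\qquad d_0\ge d/2,\quad\norm R\ll d,
\]
where $Ru$ is supported on non-split lattices. The returns contribute to both $T_pC$ and $CT_p$, and the difference of the two contributions is a finite Fourier transform, which Parseval's identity controls.

Now let $u$ be the split part of an eigenfunction, and pair the identity with the eigenfunction. The eigenvalue disappears, and we find that the mass on split lattices is at most a constant times the mass on nearby non-split ones. The non-split sets for different primes are disjoint, so the mass on the submanifold is small. This is a positive commutator argument, of the kind familiar for Schr\"odinger operators \cite{Mo}. Distinct Hecke translates of the submanifold can meet, and we handle this by a quantitative version of the induction on dimension introduced in \cite{SS1}.

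In a cusp, a similar commutator bound gives for each $p$ a four-term recurrence relating the values of $\psi$ at different heights, with bounded operators as coefficients. Averaged over many primes, these coefficients almost commute, and this prevents the mass from having a sharp peak at a large height. Working at an extremal height, with primes whose size is a power of that height, is an idea of Soundararajan \cite{So}.

\subsection{Organization of the paper}
Section~\ref{sec:notation} sets up the lattices, Hecke operators and cusps. Section~\ref{sec:homog} deduces Theorem~\ref{thm:que} from the other two theorems, and is not used afterwards. Section~\ref{sec:local} contains the commutator estimates. Theorem~\ref{thm:cusp} is proved in Section~\ref{sec:escape} and Theorem~\ref{thm:tubes} in Section~\ref{sec:nonconc}.

\section{Notation and background}\label{sec:notation}
Implied constants may depend on the data fixed in this section. They never depend on an eigenfunction or on a prime $p$.

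\subsection{Orthogonal groups and congruence lattices}\label{sec:groups}
Let $F$ be a totally real field and $\cA$ a central simple $F$-algebra of degree $N$ with an orthogonal involution. Assume that $\cA$ splits at all real places, and that the involution is adjoint to a form of signature $(n,1)$ at $r$ places $v_1,\dots,v_r$ and to a definite form at the others. The basic example is the endomorphism algebra of a quadratic space. Let $\GG^{\rm ad}$ be the identity component of the automorphism group of $\cA$ with its involution. Then $G=\prod_{i\le r}G_i$, where $G_i=\GG^{\rm ad}(F_{v_i})^0$. By the classification of groups of types $B$ and $D$ \cite[\S26]{KMRT}, every irreducible arithmetic lattice in $G$ not of triality type comes from such data.

Let $\GG$ be a connected reductive $F$-group with adjoint group $\GG^{\rm ad}$. Assume that the cocharacter $t\mapsto\mathrm{diag}(t,1,\dots,1,t^{-1})$ of $\GG^{\rm ad}$ lifts, over $\bar F$, to a cocharacter $\eta$ of $\GG$. This says that the neighbour operator belongs to the Hecke algebra of $\GG$. It holds for the special orthogonal group and for all groups with connected centre, hence in the settings of \cite{SS2,dFS1,dFS2}. (As in \cite{dFS1}, a spin group is to be replaced by a group of similitudes.)

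Let $\GG(F)^+$ be the subgroup of $\GG(F)$ that maps into $G$, and let $\Kf<\GG(\Af)$ be open and compact. Our lattice $\Gamma$ is the image of $\GG(F)^+\cap\Kf$ in $G$. Lattices containing such a $\Gamma$ are covered by pulling back. Put $X=\Gamma\bs G$, and fix a $\Kf$-invariant $\cO_F$-lattice $\cO\subset\cA$.

We choose the identification $\cA\otimes_{v_1}\R=\End(\R^{n,1})$ over the real algebraic numbers. Thus $\cA\otimes_FE=M_N(E)$ for every sufficiently large number field $E\subset\R$, and we call such fields \emph{admissible}. An element of $\GG^{\rm ad}(F)$ lying in $G$ is determined by its component in $G_1=\SO^0(n,1)$, and we often identify it with that matrix.

The base points of $\HH^n$ and of $S$ are both written $o$. Let $A_1=\{a_t\}<G_1$ be the group of translations along a geodesic through $o$, and let $M_1\simeq\SO(n-1)$ be the pointwise stabilizer of this geodesic. Put $G_{\ge2}=\prod_{i\ge2}G_i$.

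\subsection{Neighbours and Hecke operators}
Let $p$ be odd and let $V_p$ be a split quadratic space of dimension $N$ over $\Q_p$ containing self-dual lattices. Write $\cB_p$ for the set of these lattices, and $\bar L=L/pL$ for $L\in\cB_p$. Two of them are \emph{neighbours} if their intersection has index $p$ in each. We recall the standard facts \cite{Kn}, \cite[Ch.~3]{CL}. The neighbour graph is connected. The neighbours $L_\ell$ of $L$ correspond bijectively to the isotropic lines $\ell\subset\bar L$, so the degree is $d\asymp p^{N-2}$. If $x,y\in L$ is a hyperbolic pair and $\bar x$ spans $\ell$, then
\[
L=[x,y]\perp L_*,\qquad L_\ell=[p^{-1}x,py]\perp L_*,
\]
where square brackets denote the $\Z_p$-span. A non-degenerate quadratic space of dimension $k$ over $\Fp$ has $O(p^{k-1})$ non-zero isotropic vectors.

Let $\bS$ be the connected centre of $\GG$.

\begin{lem}\label{lem:primes}
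The set $\GG(F)^+\Kf$ is a subgroup of $\GG(\Af)$. There is a number field $F_0\supset F$ such that, for almost all primes $p$ splitting completely in $F_0$ and all places $v\mid p$ of $F$:
\begin{enumerate}
\item $\GG$ is split at $v$, $\cA_v=\End(V_p)$, $\cO_v=\End(L^0_p)$ for some $L_p^0\in\cB_p$, and $\Kf$ has a hyperspecial direct factor $K_v$;
\item $\bS(F_v)\subset\bS(F)\Kf$ and $\GG(F_v)\subset\GG(F)^+\Kf$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\GG^{\rm sc}$ be the simply connected cover of the derived group. By strong approximation $\GG(F)^+\Kf$ is stable under multiplication by the image of $\GG^{\rm sc}(\Af)$. This image contains all commutators, so $\GG(F)^+\Kf$ is a group.

Part (1) is standard. For (2), take a maximal $F$-torus $\TT$ with splitting field $F'$, and let $F_0$ be a narrow ray class field of $F'$ of sufficiently divisible modulus. A prime of $F'$ over $v$ then has a totally positive generator $\pi\equiv1$. For a cocharacter $\chi$ of $\TT$, the element $N_{F'/F}\chi(\pi)\in\GG(F)^+$ agrees modulo $\Kf$ with $\chi(p)\in\TT(F_v)$. Hence $\TT(F_v)\subset\GG(F)^+\Kf$, and in the same way $\bS(F_v)\subset\bS(F)\Kf$. Finally, $\GG(F_v)$ is generated by $\TT(F_v)$ and the image of $\GG^{\rm sc}(F_v)$.
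\end{proof}

Fix such an $F_0$ and a set $\cP$ of odd primes satisfying (1) and (2) which contains almost all primes that split completely in $F_0$. Fix one place $v$ over each $p\in\cP$. Let $\cB$ be the restricted product of the $\cB_p$, with base point $L^0=(L_p^0)_p$.

The group $\GG(F_v)$ acts on homothety classes of lattices in $V_p$. The subgroup $G_v'$ preserving $\cB_p$ contains $K_v$ and $\eta(p)$, so it is transitive on $\cB_p$. By the Cartan decomposition the stabilizer of $L_p^0$ is $\bS(F_v)K_v$. Let $\Lambda$ be the image in $G$ of $\GG(F)^+\cap\Kf\prod'G_v'$. By Lemma~\ref{lem:primes}, $\Lambda$ acts transitively on $\cB$ and the stabilizer of $L^0$ is $\Gamma$. Thus $X=\Lambda\bs(G\times\cB)$, and we set
\[
T_p\phi(g,L)=\sum_{L'}\phi(g,L'),
\]
where $L'$ is obtained from $L$ by replacing $L_p$ with a neighbour. We call such a replacement a \emph{step at $p$}. The self-adjoint operator $T_p$ is the Hecke operator of $K_v\eta(p)K_v$. No other Hecke operators are needed: from now on a \emph{Hecke eigenfunction} is any joint eigenfunction of the $T_p$ with $p\in\cP$.

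For $L\in\cB$, let $\cO_L\subset\cA$ be the lattice that equals $\End(L_p)$ at the chosen places and agrees with $\cO$ elsewhere. Then $\Ad(\gamma)\cO_L=\cO_{\gamma L}$ for $\gamma\in\Lambda$, and $p^2\cO_L\subset\cO_{L'}$ if $L$ and $L'$ differ by a step at $p$. A point $x\in S$ determines an operator norm on $\cA$ at each real place, through the majorant of the form at $x_i$ or through the definite form. These norms are also $\Lambda$-equivariant.

\subsection{Marked spaces}
For a countable $\Lambda$-set $\Xi$ put
\[
Y_\Xi=\Lambda\bs(S\times\cB\times\Xi)=\Gamma\bs(S\times\Xi),
\]
with the measure induced by volume and counting measure. Steps, and hence $T_p$, make sense on $Y_\Xi$. The pullback of a Hecke eigenfunction under $Y_\Xi\to Y$ satisfies the same eigenvalue equations, though it need not be square-integrable. Since $\Lambda$ acts freely on almost all of $S$, the steps at $p$ divide almost all of $Y_\Xi$ into copies of $\cB_p$.

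A $\Lambda$-invariant family of paths defines an operator: its value on $u$ at a point is the sum of the values of $u$ at the starting points of the paths that end there. A non-negative function of paths may be integrated by grouping the paths according to either endpoint, since both groupings compute the same integral over $\Lambda\bs(S\times\cB\times\cB\times\Xi)$. Together with Cauchy--Schwarz this gives the \emph{Schur test}: if at most $a$ paths start, and at most $b$ paths end, at each point, then the operator has norm at most $\sqrt{ab}$ on $L^2(Y_\Xi)$. The same holds on $L^2(X)$.

\subsection{Cusps}\label{sec:cusps}
If $Y$ is compact, put $\hgt=1$. Otherwise $\GG^{\rm ad}$ is isotropic. As the real Witt index is $1$, this forces $\cA=\End(V)$ for a quadratic space $V$ over $F$ of Witt index $1$. Let $\Xi$ be the set of isotropic lines of $V$. For $\xi=Fe\in\Xi$ put $e_\xi=\ip{\cdot}{e}e\in\cA$ and
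\[
h(x,L,\xi)=-\tfrac12\sum_w\log\norm{e_\xi}_w-h_0 .
\]
Here $w$ runs over the places of $F$, the norms are those given by $x$ and $\cO_L$, and $h_0$ is a constant. By the product formula $h$ is a well-defined function on $Y_\Xi$. For $\xi\ne\xi'$ we have $\mathrm{tr}(e_\xi e_{\xi'})\ne0$. The product formula therefore also shows that $\{h>0\}$ injects into $Y$, provided $h_0$ is large, as we assume.

Let $\hgt(y)$ be the maximum of $1$ and the values of $e^h$ over $y$. A step at $p$ changes $h$ by at most $\log p$, and so changes $\hgt$ by a factor of at most $p$. We use the following facts from reduction theory \cite{Bo}. The function $\hgt$ is continuous and proper, and each set $\{h>t\}$ has finite volume. Each $y\in Y$ has a representative $go$ with $\norm g\ll\hgt(y)^{O(1)}$. We also use that a cusp form is bounded and decays faster than every power of $\hgt$.

\begin{lem}\label{lem:cuspidal}
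Put $\rho=(n-1)/2$. A Hecke--Maass form with Laplace eigenvalue larger than $r\rho^2$ is cuspidal.
\end{lem}

\begin{proof}
A constant term depends only on the vertical coordinates $y_1,\dots,y_r$ of the upper half-space models. It is a combination of terms $\prod y_i^{\rho+s_i}$, possibly with logarithmic factors, where $\rho^2-s_i^2\in\R$ is the $i$th eigenvalue. The stabilizer of the cusp acts cocompactly by dilations on $\{\prod y_i=1\}$, so in each term that occurs the $s_i$ have the same real part. Square-integrability makes this real part negative. Hence all the $s_i$ are real, and the total eigenvalue is at most $r\rho^2$.
\end{proof}

\section{Homogeneity}\label{sec:homog}
Here we prove Theorem~\ref{thm:que}, assuming Theorems~\ref{thm:tubes} and~\ref{thm:cusp}. By Lemma~\ref{lem:cuspidal} we may take the $\psi_j$ to be cuspidal. It is enough to identify an arbitrary subsequential limit $\bar\mu$ of the $\mu_{\psi_j}$. By Theorem~\ref{thm:cusp}, $\bar\mu$ is a probability measure.

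After passing to a subsequence and renumbering the factors, the first partial eigenvalue of each $\psi_j$ is the largest. We use the equivariant microlocal lift of \cite[Thm.~1.6]{SV1} and \cite{Si}, in the same form as \cite[\S3]{SS1}. Along a further subsequence it gives Hecke eigenfunctions $\phi_j\in L^2(X)$ of norm one such that $|\phi_j|^2dg$ converges to an $A_1$-invariant measure $\mu$ projecting to $\bar\mu$. We show that $\mu$ is Haar measure.

Let $X_{\rm sing}$ be the set of $\Gamma g$ such that $g_1o$ lies in a proper subspace of $\R^{n,1}$ defined over a number field. There are countably many such subspaces, so Theorem~\ref{thm:tubes} gives
\begin{equation}\label{eq:sing}
\mu(X_{\rm sing})=0 .
\end{equation}

\subsection{Positive entropy}
Fix a compact neighbourhood $U$ of the identity in $M_1A_1\times G_{\ge2}$. Let $U_\eps$ be its open $\eps$-neighbourhood in $G$ for a left-invariant metric.

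\begin{prop}\label{prop:entropy}
There is $\kappa>0$ such that $\mu(\Gamma gU_\eps)\ll\eps^{\kappa/2}$, uniformly for $g$ in a compact set.
\end{prop}

\begin{proof}
Fix an admissible field $E$ and let $c$ be given by Theorem~\ref{thm:tubes}. Let $\eps$ be small, and put $Q=\eps^{-\kappa}$ and $\cQ=\cP\cap[Q,2Q]$. By Chebotarev's theorem $\#\cQ\gg Q/\log Q$. For $p,q\in\cQ$, let $\cR_{p,q}$ be the set of $\gamma\in\Lambda$ such that $\gamma gU_\eps$ meets $gU_\eps$ and $\gamma L^0$ can be reached from $L^0$ in at most four steps at $p$ or $q$.

Such a $\gamma$ is bounded at every infinite place, and $(pq)^8\Ad(\gamma)^{\pm1}$ maps $\cO$ into itself. Moreover $g_1^{-1}\gamma g_1$ is within $O(\eps)$ of $M_1A_1$. Up to sign, the products of two entries of $\gamma$ are the matrix coefficients of $\Ad(\gamma)$ on $M_N(E)$. Hence, for $\gamma,\gamma'\in\cR_{p,q}$, the matrices $\gamma\gamma'\gamma^{-1}\gamma'^{-1}-1$ and $(\gamma^{-1}\gamma')^2-1$ lie in $M_N(E)$ and have size at most $Q^b$, for a constant $b\ge1$. We take $\kappa=1/(2Nbc)$ and distinguish two cases.

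\emph{Case 1: some $\cR_{p,q}$ contains distinct $\gamma,\gamma'$ that do not commute, or for which $\gamma^{-1}\gamma'$ is unipotent.} Let $\beta\ne1$ be the commutator, or $(\gamma^{-1}\gamma')^2$, respectively. Then $g_1^{-1}\beta g_1$ is within $O(\eps^{1/N})$ of $M_1$. For the commutator this holds because $A_1$ is central in $M_1A_1$. If a unipotent element is within $O(\eps)$ of a bounded element $ma_t$, then comparing characteristic polynomials gives $(e^t-1)^N=O(\eps)$, which settles the other alternative.

It follows that $|(\beta-1)x_1|\ll\eps^{1/N}=Q^{-2bc}$ for all $x\in gU_\eps o$. A non-zero row of $\beta-1$ now shows that the open set $gU_\eps o$ lies in $\Omega(Q^b)$, for a fixed compact set $\Omega$. Theorem~\ref{thm:tubes} gives $\mu(\Gamma gU_\eps)\ll Q^{-1}$.

\emph{Case 2: there is no such pair.} This is the situation of \cite{BL,SV2}. We first show that $\#\cR_{p,q}=O(1)$. The operators $\Ad(\gamma)$, $\gamma\in\cR_{p,q}$, generate a commutative $F$-algebra of bounded dimension. It has boundedly many characters $\omega$, each with values in a number field of bounded degree. The numbers $\omega(\gamma)^{\pm1}$ have bounded conjugates and become integral on multiplication by $(pq)^8$. So there are $O(1)$ possibilities for the fractional ideal generated by $\omega(\gamma)$. Two values that generate the same ideal differ by a unit of bounded degree with bounded conjugates, so there are $O(1)$ possibilities for $\omega(\gamma)$. If $\omega(\gamma)=\omega(\gamma')$ for all $\omega$, then $\gamma^{-1}\gamma'$ is unipotent, and so $\gamma=\gamma'$. This proves the bound.

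Let $\phi=\phi_j$ and $T_p\phi=\lambda_p\phi$. As in \cite{IS}, put
\[
\tau_p=T_p/\lambda_p\ \text{ if }\lambda_p^2\ge d/2,\qquad
\tau_p=(T_p^2-d)/(\lambda_p^2-d)\ \text{ otherwise},
\]
so that $\tau_p\phi=\phi$. By Lemma~\ref{lem:paths} below, a row of the matrix of $T_p^2-d$ on $\cB_p$ has entries at most $p+1$, and the sum of their squares is $O(d^2)$. So the rows of $\tau_p$ have $\ell^2$-norm $O(1)$ and entries $O(1/p)$. The kernel of $\tau_p\tau_q$ is therefore $O(1)$ if $p=q$ and $O(Q^{-2})$ if $p\neq q$.

Let $u$ be the restriction of $\phi$ to $\Gamma gU_\eps$, and let $\tau=\sum_{p\in\cQ}\tau_p$. From any point of $\Gamma gU_\eps$, at most $\#\cR_{p,q}$ terms of $\tau_p\tau_q$ lead back to this set. By the Schur test,
\[
\#\cQ\,\norm u^2=\ip{\tau u}{\phi}\le\norm{\tau u}
\ll\bigl(\#\cQ+(\#\cQ)^2Q^{-2}\bigr)^{1/2}\norm u .
\]
Thus $\norm u^2\ll1/\#\cQ\ll Q^{-1/2}$, and we let $j\to\infty$.
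\end{proof}

\begin{cor}\label{cor:entropy}
Almost every $A_1$-ergodic component of $\mu$ has positive entropy.
\end{cor}

\begin{proof}
We use the standard criterion (\cite[Prop.~3.2]{ELMV}; see also \cite[\S4.1 and Appendix]{Sh}). Let $B\subset G$ be a small neighbourhood of the identity. An $A_1$-invariant probability measure has positive entropy if, for some $\alpha>0$, it gives mass $O(e^{-\alpha t})$ to the Bowen balls $x\bigcap_{|s|\le t}a_sBa_{-s}$, locally uniformly in $x$. These balls lie in $xU_\eps$ with $\eps\ll e^{-t}$. If the components of zero entropy carried positive mass, the normalized restriction of $\mu$ to their union would satisfy the criterion, which is absurd.
\end{proof}

\subsection{Measure rigidity}
Fix $p\in\cP$. Let $G_p=\GG^{\rm ad}(F_v)$, let $K_p<G_p$ be the stabilizer of $L_p^0$, and let $\Gamma_p<\Lambda$ be the subgroup fixing $L_q^0$ for all $q\ne p$. Lift $\mu$ to a $K_p$-invariant probability measure $\tilde\mu$ on the open subset $\Gamma\bs(G\times K_p)$ of $\Gamma_p\bs(G\times G_p)$. It is called \emph{$G_p$-recurrent} if, for every measurable set $B$ and almost every $z\in B$, the set $\{g\in G_p:zg\in B\}$ is unbounded. The following lemma is the analogue of \cite[Thm.~8.1]{Li}.

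\begin{lem}\label{lem:recurrence}
The measure $\tilde\mu$ is $G_p$-recurrent.
\end{lem}

\begin{proof}
By Macdonald's Plancherel formula \cite{Mac}, the spectral measure of $T_p$ on $\ell^2(\cB_p)$ at a vertex is the image of an absolutely continuous measure on a torus under a non-constant trigonometric polynomial. So it has no atoms. Let $\alpha>0$. By compactness there is a finite set of polynomials $P$ with $\norm{P(T_p)\delta_{L_p^0}}^2\le\alpha$, such that each $\lambda\in[-d,d]$ satisfies $P(\lambda)>1$ for one of them.

Normalize $\vol(K_p)=1$. Cauchy--Schwarz gives $|\phi_j(z)|^2\le\alpha\int|\phi_j(zg)|^2dg$, the integral being over a compact subset of $G_p$ independent of $j$. In the limit, $\tilde\mu(B)\le\alpha\int_{G_p}\tilde\mu(Bg)\,dg$ for all Borel sets $B$. If recurrence failed, some $B$ of positive measure would have $\{g:Bg\cap B\ne\emptyset\}$ contained in a compact set $K'$. By Fubini's theorem the last integral would be at most $\vol(K')$. Letting $\alpha\to0$ gives a contradiction.
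\end{proof}

We need the following consequence of the theorem of Einsiedler and Lindenstrauss; compare its statements in \cite[\S3.2]{SS1} and \cite[\S1.4]{SS2}.

\begin{thm}[{\cite[Thm.~1.5]{EL}}]\label{thm:EL}
Let $\tilde\mu$ be an $A_1$-invariant, $G_p$-recurrent probability measure on $\Gamma_p\bs(G\times G_p)$. Assume that almost all its $A_1$-ergodic components have positive entropy, and that almost every point has finite stabilizer in $M_1\times G_{\ge2}\times G_p$. Then $\tilde\mu$ is an average of probability measures, each invariant under $A_1$ and under a non-compact connected semisimple subgroup of $G_1$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:que}]
Suppose that the point $\Gamma_p(g,g_p)$, with $g_p\in K_p$, has a non-trivial stabilizer in $M_1\times G_{\ge2}\times G_p$. Then some $\gamma\ne1$ in $\Gamma_p$ fixes $g_1o$. As $\gamma$ has algebraic entries, $\Gamma g\in X_{\rm sing}$. So Theorem~\ref{thm:EL} applies, by \eqref{eq:sing}, Corollary~\ref{cor:entropy} and Lemma~\ref{lem:recurrence}.

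A closed connected subgroup of $G_1$ containing a non-compact semisimple group fixes no point of $\HH^n$ or of its boundary. By \cite[\S4.4]{CG} it is the product of $\SO^0(W)$ and a compact subgroup of $\SO(W^\perp)$, for a Lorentzian subspace $W$ with $\dim W\ge3$. If the subgroup contains $A_1$, then $A_1$ acts trivially on $W^\perp$, and so $o\in W$. Hence $\mu$ is an average of probability measures $\nu$, each invariant and ergodic under some such group $\SO^0(W_0)$ with $o\in W_0$. By \eqref{eq:sing}, it suffices to show that each $\nu$ is Haar measure or is carried by $X_{\rm sing}$.

By Ratner's theorem \cite{Ra}, $\nu$ is the invariant measure on a closed orbit $\Gamma gH$ of a closed group $H\supset\SO^0(W_0)$. The group $(H\cap G_1)^0$ has the form just described, for some $W\supset W_0$. It is normal in $H$, so $H$ preserves $W$. If $W=\R^{n,1}$ then $\nu$ is $G_1$-invariant, and it is Haar measure because $\Gamma$ is irreducible.

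Otherwise put $W'=g_1W$. Every $g'\in gH$ has $g_1'o\in W'$, so it remains to see that $W'$ is defined over a number field. The group $\Gamma\cap gHg^{-1}$ is a lattice in $gHg^{-1}$. Its commutant in $M_N(\R)$ is an algebra defined over a number field, and contains the orthogonal projection onto $W'$. By the Borel density theorem, a matrix commuting with this lattice commutes with all unipotent one-parameter subgroups of $gHg^{-1}$. It therefore commutes with $\SO^0(W')$, and so preserves $W'$ and $W'^\perp$. Thus the projection is one of the finitely many central idempotents of the commutant, and its entries are algebraic.
\end{proof}

\section{Commutators on the neighbour graph}\label{sec:local}
In this section $p\in\cP$ is large and $T=T_p$. All steps are at $p$, and we omit the subscript $p$ on lattices.

\subsection{Paths of length two}
A path $L,L',L''$ with $L''\ne L$ determines two distinct isotropic lines of $\bar L'$, leading to $L$ and to $L''$. Call the path \emph{bent} if these lines are orthogonal, and \emph{straight} otherwise.

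\begin{lem}\label{lem:paths}\leavevmode
\begin{enumerate}
\item For a straight path there is a hyperbolic pair $x,y$ such that, omitting a common orthogonal summand,
\[
L=[x,y],\quad L'=[p^{-1}x,py],\quad L''=[p^{-2}x,p^2y].
\]
The only common neighbour of $L$ and $L''$ is $L'$.
\item For a bent path there are orthogonal hyperbolic pairs $x,y$ and $z,w$ such that, omitting a common orthogonal summand,
\[
L=[x,y,z,w],\quad L'=[p^{-1}x,py,z,w],\quad L''=[p^{-1}x,py,p^{-1}z,pw].
\]
The common neighbours of $L$ and $L''$ are the $p+1$ lattices $L_\ell$ with $\ell$ in the totally isotropic plane $\Pi=\Fp\bar x+\Fp\bar z$.
\item Given a first step $L\to L_\ell$, each totally isotropic plane $\Pi\supset\ell$ arises from exactly $p$ bent continuations. There are $O(p^{N-3})$ bent continuations in all.
\end{enumerate}
\end{lem}

\begin{proof}
By Witt's theorem and Hensel's lemma, generators of the two lines in $\bar L'$ lift to a hyperbolic pair in the straight case, and to members of two orthogonal hyperbolic pairs in the bent case. This gives the normal forms. They show that the line of any common neighbour lies in the image of $L\cap pL''$ in $\bar L$, and that this image is $\Fp\bar x$ in case (1) and $\Pi$ in case (2). In case (2) we may change the basis $x,z$ by an element of $\mathrm{GL}_2(\Z_p)$, and $y,w$ dually, without changing $L$ or $L''$. So every line of $\Pi$ occurs.

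For (3), write $L_\ell=[p^{-1}x,py]\perp L_*$. The bent continuations are along the vectors $z+t\,py$, where $\bar z\in\bar L_*$ is non-zero and isotropic and $t\in\Fp$. The associated plane is $\Fp\bar x+\Fp\bar z$, whatever the value of $t$.
\end{proof}

The cancellation in both commutators comes from the next lemma.

\begin{lem}\label{lem:fourier}
Let $0\ne c\in\bar L$, and let $(u_\ell)$ be complex numbers indexed by the lines $\ell\subset c^\perp$. Then
\[
\sum_m\Bigl|\sum_\ell\bigl(p\,1_{m\perp\ell}-1\bigr)u_\ell\Bigr|^2\le2p^{N-1}\sum_\ell|u_\ell|^2,
\]
where $m$ runs over the isotropic lines for which $m+\Fp c$ is not totally isotropic.
\end{lem}

\begin{proof}
If $y$ generates $m$, the inner sum equals
\[
\Phi(y)=\sum_\ell\ \sum_{0\ne z\in\ell}e^{2\pi i\ip yz/p}\,u_\ell .
\]
By Parseval, $\sum_{y\in\bar L}|\Phi(y)|^2=p^N(p-1)\sum|u_\ell|^2$. The function $\Phi$ is constant on the cosets of $\Fp c$. If $y$ generates one of the lines $m$, the polynomial $\ip{y+tc}{y+tc}$ in $t$ is non-zero, so at most two of the $p$ points in the coset of $y$ are isotropic. Since each $m$ has $p-1$ generators, the bound follows.
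\end{proof}

\subsection{Lattices split by a reflection}
Consider a marked space in which each marking determines, $\Lambda$-equivariantly, an orthogonal involution $\theta\ne\pm1$ of $V_p$. Put $b(x,y)=\ip{\theta x}{y}$. Call $L$ \emph{split} if $\theta L=L$, or equivalently if $b$ is integral on $L$. In that case $\bar L=\bar L_+\perp\bar L_-$, where the eigenspaces are non-degenerate of dimensions $N_\pm\ge1$. The isotropic lines $\ell=\Fp(x_++x_-)$ of a split lattice, and the corresponding steps, are of three kinds.
\begin{itemize}
\item \emph{Stable}: $x_+=0$ or $x_-=0$. Since $\theta L_\ell=L_{\theta\ell}$, these are exactly the lines for which $L_\ell$ is split. There are $O(p^{N-3})$ of them.
\item \emph{Mixed}: $x_+$ and $x_-$ are both non-zero and isotropic. There are $O(p^{N_+-1}p^{N_--1}/p)=O(p^{N-3})$ of them.
\item \emph{Outward}: $b$ does not vanish on $\ell$; equivalently, $x_+$ and $x_-$ are anisotropic. Their number $d_0$ is at least $d/2$, as $p$ is large.
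\end{itemize}
Let $P$ be multiplication by the indicator function of the split points. Let $C$ be the operator defined by the outward steps from split points.

\begin{prop}\label{prop:reflection}
We have $\norm C\le\sqrt d$ and $\norm{[T,P]}\ll\sqrt d$. Moreover
\[
(TC-CT)P=d_0P+R,\qquad\norm R\ll d,
\]
where $Ru$ is supported on non-split points within two steps of the support of $u$.
\end{prop}

\begin{proof}
For a non-split lattice $L'$, let $j\ge1$ be minimal such that $p^jb$ is integral on $L'$. Let $I(L')\subset\bar L'$ be the orthogonal complement, for $\ip\cdot\cdot$, of the radical of $p^jb$ modulo $p$. This subspace will let us retrace paths from their endpoints.

Suppose $L'=[p^{-1}x,py]\perp L_*$ is reached by an outward step from a split lattice $L$. As $b(x,x)$ is a unit, $j=2$ and $I(L')$ is spanned by $py$. This is the line leading back to $L$. So at most one outward step ends at any point, and $\norm C\le\sqrt d$.

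A split neighbour of a non-split lattice $L'$ is also a neighbour of $\theta L'\ne L'$. By Lemma~\ref{lem:paths},
\begin{equation}\label{eq:few}
\text{a non-split lattice has at most $p+1$ split neighbours.}
\end{equation}
The mixed steps therefore define an operator of norm $O((p^{N-3}p)^{1/2})$. Hence $\norm{(1-P)TP}\ll\sqrt d$. The bound for $[T,P]=(1-P)TP-PT(1-P)$ follows.

The operator $TC$ is defined by the paths $L,L',L''$ with $L$ split and the first step outward. Those with $L''=L$ contribute $d_0P$. We divide the others into four families, using the coordinates of Lemma~\ref{lem:paths}. In each of them $b(x,x)$ is a unit, so $L''$ is not split.

(i) \emph{Straight paths.} On $L''$ we have $j=4$, and $I(L'')$ is spanned by $p^2y$. So $L''$ determines $L'$, which determines $L$. This family has norm at most $d$.

For a bent path we have $j=2$ on $L''$. Modulo $p$, the form $p^2b$ vanishes except on the block of $p^{-1}x$ and $p^{-1}z$, where it is the form $b|_\Pi$. This form has rank $1$ or $2$.

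(ii) \emph{Bent paths with $b|_\Pi$ of rank $2$.} Here $I(L'')$ is the plane spanned by $py$ and $pw$, and it contains the line leading to $L'$. So at most $p+1$ such paths end at any point, while $O(dp^{N-3})$ start at any point. The norm is $O(d)$.

If $b|_\Pi$ has rank $1$, let $\ell_0$ be its radical, and choose the coordinates so that $\bar z$ spans $\ell_0$. Then $I(L'')$ is spanned by $py$, and this line leads from $L''$ to
\[
L_{\ell_0}=[x,y,p^{-1}z,pw].
\]

(iii) \emph{Rank $1$, with $\ell_0$ not stable.} The endpoint $L''$ determines the non-split lattice $L_{\ell_0}$. By \eqref{eq:few} there are at most $p+1$ choices of $L$, and then at most $p+1$ choices of $L'$. To count the paths from a given $L$, fix the first step. Both forms vanish modulo $p$ on the pairs $(x,z)$ and $(z,z)$. So each $\bar z_\pm$ is a non-zero isotropic vector in the non-degenerate space $\bar L_\pm\cap\bar x_\pm^\perp$, which has dimension $N_\pm-1$. This leaves $O(p^{N-5})$ choices of $\ell_0$. By Lemma~\ref{lem:paths}(3), $O(dp^{N-4})$ such paths start at $L$. The norm is $O((dp^{N-4}p^2)^{1/2})=O(d)$.

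(iv) \emph{Rank $1$, with $\ell_0$ stable.} Now $\tilde L=L_{\ell_0}$ is split, and $L,\tilde L,L''$ is a bent path consisting of a stable step and an outward step. Conversely, take any such bent path, and write
\[
L=[x,y,z,w],\quad\tilde L=[x,y,p^{-1}z,pw],\quad L''=[p^{-1}x,py,p^{-1}z,pw].
\]
Then $b(x,x)$ is a unit, and $p$ divides $b(x,z)$ and $b(z,z)$ because $\tilde L$ is split. So the $p$ lines of $\Pi$ other than $\Fp\bar z$ give exactly $p$ paths of family (iv) from $L$ to $L''$.

Let $R'$ be the operator of family (iv) minus $CTP$. The operator $CTP$ is defined by \emph{all} paths consisting of a stable step and an outward step. So $R'u$ is supported on the points $\tilde L_m$ with $\tilde L$ split and $m$ outward. Such a point determines $\tilde L$, and
\[
R'u(\tilde L_m)=\sum_{\ell\ \mathrm{stable}}\bigl(p\,1_{m\perp\ell}-1\bigr)u(\tilde L_\ell).
\]
Apply Lemma~\ref{lem:fourier} to the stable lines of each eigenspace in turn, with $c$ an anisotropic vector of the other eigenspace. This gives
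\[
\sum_m|R'u(\tilde L_m)|^2\ll p^{N-1}\sum_{\ell\ \mathrm{stable}}|u(\tilde L_\ell)|^2 .
\]
Integrating over the split points, we get $\norm{R'u}^2\ll p^{N-1}p^{N-3}\norm u^2\ll d^2\norm u^2$. The operator $R$ is the sum of $R'$ and the operators of families (i)--(iii).
\end{proof}

Over a number field, one reflection gives several involutions of $V_p$. Suppose then that each marking determines involutions $\theta_1,\dots,\theta_k$ as above. Call a point \emph{totally split} if it is split for all of them. We write $\norm f_\cS$ for the $L^2$-norm of $f$ on a set $\cS$.

\begin{cor}\label{cor:leak}
Let $\cS$ be a measurable set of totally split points. Let $\cN$ be the set of points within two steps of $\cS$ that are not totally split. Let $\partial$ be the set of all endpoints of steps joining $\cS$ to a totally split point outside $\cS$. If $Tf=\lambda f$ with $\lambda\in\R$, and $f$ is square-integrable on the points within two steps of $\cS$, then
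\[
\norm f_\cS^2\ll_k\norm f_\cN^2+d\,\norm f_\partial^2 .
\]
\end{cor}

\begin{proof}
Let $P=P_1\cdots P_k$ be the indicator of the totally split points. Then $\norm{[T,P]}\le\sum_i\norm{[T,P_i]}\ll\sqrt d$. Put $u=1_\cS f$. The function $(T-\lambda)u=[T,1_\cS]f$ involves only steps with exactly one endpoint in $\cS$. Those whose other endpoint is not totally split contribute $(1-P)TPu-1_\cS PT(1-P)1_\cN f$. The rest have both endpoints in $\partial$. Hence
\[
\norm{(T-\lambda)u}\ll\sqrt d\,\bigl(\norm u+\norm f_\cN\bigr)+d\,\norm f_\partial .
\]
Take $C$ and $R$ from Proposition~\ref{prop:reflection} for $\theta_1$. Since $f$ is an eigenfunction,
\[
0=\ip{(T-\lambda)Cu}{f}=\ip{d_0u}{u}+\ip{C(T-\lambda)u+Ru}{f}.
\]
The function $C(T-\lambda)u+Ru$ is supported on $\cN$. Therefore
\[
d\norm u^2\ll d\,\bigl(\norm u+\norm f_\cN+\sqrt d\,\norm f_\partial\bigr)\norm f_\cN,
\]
which implies the claim.
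\end{proof}

\subsection{Lattices seen from a cusp}
Now take the marked space $Y_\Xi$ of \S\ref{sec:cusps}. At a point $(x,L,\xi)$, let $e$ generate the intersection of $L$ with the $p$-adic completion of $\xi$. Call the step along $\ell$ \emph{up} if $\ell=\Fp\bar e$, \emph{down} if $\ell\not\perp\bar e$, and \emph{level} otherwise. In the new lattice the generator is $p^{-1}e$, $pe$ or $e$, so $h$ changes by $\log p$, $-\log p$ or $0$ respectively. Each point has one up step, $p^{N-2}$ down steps and $O(p^{N-3})$ level steps. Let $C$ and $B$ be the operators defined by the down steps and the level steps. Then
\begin{equation}\label{eq:Tcusp}
T=C+C^*+B,\qquad C^*C=p^{N-2},\qquad B^*=B .
\end{equation}

\begin{prop}\label{prop:horo}
We have $\norm{BC-CB}\ll p^{N-2}$.
\end{prop}

\begin{proof}
After a down step, the line leading back is the up line. So a down step followed by a level step is a bent path from some $L$ to some $L''$, and its plane $\Pi$ is not orthogonal to $\bar e$. This plane contains $p$ down lines and one level line. Comparing heights, $L$ is joined to $L''$ by $p$ paths of type down--level and by one bent path of type level--down.

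Conversely, the plane of a bent level--down path is not orthogonal to $\bar e$. Otherwise the normal form would give $e\in L''$, which is impossible since $L''$ is lower than $L$.

Every point has the form $\tilde L_m$ for a unique $\tilde L$ and a unique down line $m$. We have shown that
\[
(BC-CB)u(\tilde L_m)=\sum_{\ell\ \mathrm{level}}\bigl(p\,1_{m\perp\ell}-1\bigr)u(\tilde L_\ell).
\]
Apply Lemma~\ref{lem:fourier} with $c$ spanning the up line of $\tilde L$, and integrate. This gives $\norm{(BC-CB)u}^2\ll p^{N-1}p^{N-3}\norm u^2$.
\end{proof}

\section{Non-escape of mass}\label{sec:escape}
Let $\psi$ be a cuspidal Hecke--Maass form of norm one, and let $f$ be its pullback to $Y_\Xi$. Put $\chi(t)=\min(1,\max(0,t))$ and
\[
f_t=\chi(h-t)f\in L^2(Y_\Xi)\qquad(t\in\R).
\]
The norm $\norm{f_t}$ is continuous and non-increasing in $t$. It is at most $1$ for $t\ge0$, and it decays faster than every exponential, at a rate depending on $\psi$. Since $\chi$ is Lipschitz,
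\begin{equation}\label{eq:lip}
\norm{f_{t'}-f_t}\le|t'-t|\,\norm{f_{t-2}}\qquad(|t'-t|\le1).
\end{equation}

\begin{lem}\label{lem:fourterm}
For each large $p\in\cP$ there are operators $Z_{p,i}$ on $L^2(Y_\Xi)$, for $-1\le i\le2$, with $Z_{p,0}=1$, $\norm{Z_{p,i}}\ll1$ and
\[
\sum_{i=-1}^2Z_{p,i}\,f_{t-i\log p}=0\qquad(t\in\R).
\]
For $p\ne q$, each $Z_{p,i}$ commutes with each $Z_{q,k}$ and with its adjoint.
\end{lem}

\begin{proof}
Say that a bounded operator $Z$ has \emph{shift} $s$ if $\omega(h)Z=Z\,\omega(h+s)$ for all bounded Borel functions $\omega$. Such operators act on the functions that are square-integrable on every set $\{h>t\}$, and in particular on $f$.

Let $T_p\psi=\lambda\psi$. In the notation of \eqref{eq:Tcusp}, put
\[
U=p^{1-N/2}C,\qquad B_\lambda=p^{1-N/2}(\lambda-B),\qquad J=(1+B_\lambda^2)^{-1}.
\]
Then $U$ is an isometry of shift $-\log p$, and $U^*$ has shift $\log p$. The operators $B_\lambda$ and $J$ are self-adjoint of shift $0$. The norm of $B_\lambda$ may be large, but $\norm J\le1$ and $\norm{JB_\lambda}\le1$, and $\norm{[U^*,B_\lambda]}\ll1$ by Proposition~\ref{prop:horo}.

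The eigenvalue equation reads $B_\lambda f=Uf+U^*f$. Applying $U^*$ and $B_\lambda$ to it gives
\[
f=\bigl(B_\lambda U^*+[U^*,B_\lambda]-U^{*2}\bigr)f,\qquad
B_\lambda^2f=\bigl(B_\lambda U+B_\lambda U^*\bigr)f .
\]
Add these equations and apply $J$. The result is $\sum_iZ_{p,i}f=0$, where $Z_{p,0}=1$ and
\[
Z_{p,-1}=-JB_\lambda U,\qquad Z_{p,1}=-J\bigl(2B_\lambda U^*+[U^*,B_\lambda]\bigr),\qquad Z_{p,2}=JU^{*2}.
\]
As $Z_{p,i}$ has shift $i\log p$, multiplying by $\chi(h-t)$ gives the recurrence.

The type of a step at $p$ depends only on the $p$-components of the lattices and on $\xi$. So the operators $B,C,C^*$ at $p$ commute with those at $q$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
Put $\delta=1/25$. We may assume that $f_1\ne0$. Let $t_0$ be a point at which $\norm{f_t}e^{\delta t}t^{-400}$ attains its maximum on $[1,\infty)$. We show that $t_0$ is bounded independently of $\psi$. It will follow that $\norm{f_t}^2\ll t^{800}e^{-2t/25}\ll e^{-t/13}$ for $t\ge1$. This suffices, because $\mu_\psi\{\hgt\ge e^{t+1}\}\le\norm{f_t}^2$.

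Suppose that $t_0$ is large. Below, $o(1)$ refers to $t_0\to\infty$ and is uniform in $\psi$. By maximality,
\begin{equation}\label{eq:max}
\norm{f_{t_0-t}}\le e^{\delta t}(1-t/t_0)^{400}\norm{f_{t_0}}\qquad(t\le t_0-1).
\end{equation}
By Chebotarev's theorem and the pigeonhole principle, there is $s$ with $|s-t_0/5|\le1$ for which the set
\[
\cQ=\{p\in\cP:|\log p-s|\le e^{-s/2}\}
\]
has at least $e^{s/3}$ elements. Put
\[
\sigma=e^{(\delta-400/t_0)s}\in[1,e^{\delta s}],\qquad
u_j=\sigma^{-j}f_{t_0-js},\qquad
Z_i=\frac{\sigma^i}{\#\cQ}\sum_{p\in\cQ}Z_{p,i}.
\]
For $1\le|j|\le3$, the number $x=js/t_0$ satisfies $1/6\le|x|<1$, and so $(1-x)e^x\le0.99$. By \eqref{eq:max},
\begin{equation}\label{eq:peak}
\norm{u_j}\le0.99^{400}\norm{u_0}\le\tfrac1{50}\norm{u_0}\qquad(1\le|j|\le3).
\end{equation}
We show that the recurrence does not allow such a peak.

Let $-1\le k\le2$, and apply Lemma~\ref{lem:fourterm} with $t=t_0+ks$ and $p\in\cQ$. By \eqref{eq:lip} and \eqref{eq:max}, replacing $\log p$ by $s$ causes an error of norm
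\[
\ll e^{-s/2}\norm{f_{t_0-3s-2}}\ll e^{3\delta s-s/2}\norm{u_0}.
\]
Averaging over $\cQ$ and multiplying by $\sigma^k$, we obtain
\[
\Bigl\lVert\sum_iZ_iu_{i-k}\Bigr\rVert\ll e^{5\delta s-s/2}\norm{u_0}.
\]
Now apply $Z_k^*$, which has norm $O(\sigma^2)$, and sum over $k$. Put $\Sigma=\sum_kZ_k^*Z_k$, and note that $\Sigma\ge1$ because $Z_0=1$. Since $7\delta<1/2$,
\begin{equation}\label{eq:sigma}
\Bigl\lVert\Sigma u_0+\sum_{i\ne k}Z_k^*Z_i\,u_{i-k}\Bigr\rVert=o(1)\norm{u_0}.
\end{equation}

Operators at different primes commute. So the commutator of any two of the operators $Z_i,Z_k^*$ has norm $O(\sigma^4/\#\cQ)$. Since $8\delta<1/3$, reordering the factors gives
\[
\sum_{i,k}(Z_k^*Z_i)(Z_k^*Z_i)^*=\Sigma^2+O(\sigma^8/\#\cQ)\le2\Sigma^2 .
\]
Every summand is a positive operator, so $\norm{\Sigma^{-1}Z_k^*Z_i}\le\sqrt2$ for all $i$ and $k$. Apply $\Sigma^{-1}$ to \eqref{eq:sigma} and use \eqref{eq:peak} for the twelve pairs $i\ne k$. We find
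\[
\norm{u_0}\le\Bigl(\frac{12\sqrt2}{50}+o(1)\Bigr)\norm{u_0}.
\]
As $u_0\ne0$, this is impossible for large $t_0$.
\end{proof}

\section{Non-concentration on totally geodesic submanifolds}\label{sec:nonconc}
In proving Theorem~\ref{thm:tubes} we may enlarge $E$, so assume that it is admissible. Constants may now depend on $E$, and $D$ is assumed to be large.

Let $W\subsetneq\R^{n,1}$ be a subspace defined over $E$ that meets $\HH^n$. Let $\theta=\theta_W\in M_N(E)$ act by $1$ on $W$ and by $-1$ on $W^\perp$, and put $\HH_\theta=W\cap\HH^n$. For $0\le k\le n-1$, let $\Theta_k$ be the set of these reflections with $\dim\HH_\theta=k$. The group $\Lambda$ acts on $\Theta_k$ by conjugation.

Let $\den_L(\theta)$ be the least positive integer whose product with $\theta$ lies in $\cO_L\otimes_{\cO_F}\cO_E$. Let $\norm\theta_{x,L}$ be the maximum of $\den_L(\theta)$ and of the operator norms at $x$ of the images of $\theta$ under the embeddings $E\to\C$. Both $\norm\theta_{x,L}$ and $\dist(x_1,\HH_\theta)$ are functions on $Y_{\Theta_k}$. If $x=go$ with $\norm g\le D^{O(1)}$, then $\norm\theta_{x,L^0}\le D^{O(1)}$ if and only if $\theta$ has size $D^{O(1)}$.

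Let $\cE_k(D,\eps)$ be the set of $y=\Gamma x$ with $\hgt(y)\le D$ for which some $\theta\in\Theta_0\cup\dots\cup\Theta_k$ satisfies
\[
\norm\theta_{x,L^0}\le D,\qquad\dist(x_1,\HH_\theta)\le\eps .
\]
Put $\cE_{-1}(D,\eps)=\emptyset$.

\begin{lem}\label{lem:dioph}
There is $b_0\ge1$ with the following property. Let $x=go$ with $\norm g\le D$. Let $a$ be a non-zero matrix over $E$ of size at most $D$, with $N$ columns and at most $2N$ rows. Suppose that $|ax_1|\le\eps\le D^{-b_0}$. Then $W=\ker a$ meets $\HH^n$, and $\theta=\theta_W$ satisfies
\[
\norm\theta_{x,L^0}\le D^{b_0},\qquad\dist(x_1,\HH_\theta)\le D^{b_0}\eps .
\]
\end{lem}

\begin{proof}
A non-zero element of $E$ of size $D^{O(1)}$ has an inverse of size $D^{O(1)}$, as one sees by taking its norm to $\Q$. Apply this to a non-zero minor of $a$ of maximal order. Cramer's rule then gives a basis of $W$ of size $D^{O(1)}$, and a vector $x'\in W$ with $|x'-x_1|\le D^{O(1)}\eps$. So $\ip{x'}{x'}=-1+O(D^{O(1)}\eps)$. If $b_0$ is large, a multiple of $x'$ therefore lies in $\HH^n$, within distance $D^{O(1)}\eps$ of $x_1$. In particular $W$ is non-degenerate. Inverting the Gram matrix of the basis shows that $\theta$ has size $D^{O(1)}$.
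\end{proof}

\begin{prop}\label{prop:induction}
For $-1\le k\le n-1$ there is $c_k\ge1$ such that every cuspidal Hecke--Maass form $\psi$ of norm one satisfies
\[
\mu_\psi\bigl(\cE_k(D,D^{-c_k})\bigr)\ll D^{-1}.
\]
\end{prop}

\begin{proof}
We use induction on $k$, starting from $c_{-1}=1$. Let $k\ge0$ and $\eps=D^{-c_k}$, where $c_k\ge c_{k-1}$ is chosen below. Let $f$ be the pullback of $\psi$ to $Y_{\Theta_k}$. Put $Q=D^2$ and $D_1=D^{26N+2}$, and define subsets $\cS\subset\cS'$ of $Y_{\Theta_k}$ by
\begin{align*}
\cS&=\{\norm\theta_{x,L}\le D,\ \ \dist(x_1,\HH_\theta)\le\eps,\ \ \hgt\le D_1\},\\
\cS'&=\{\norm\theta_{x,L}\le(2Q)^4D,\ \ \dist(x_1,\HH_\theta)\le\eps,\ \ \hgt\le(2Q)^2D_1\}.
\end{align*}
The set $\cE_k(D,\eps)$ is covered by $\cE_{k-1}(D,\eps)$ and the image of $\cS$. So it suffices to prove that $\norm f_\cS^2\ll D^{-1}$.

\emph{Step 1: the map $\cS'\to Y$ is injective away from a set of small mass.} Represent a point $y$ of its image by $x=go$ with $\norm g\le D^{O(1)}$. The points of $\cS'$ over $y$ are given by reflections of size $D^{O(1)}$, so there are at most $D^{O(1)}$ of them. If there are two, say $\theta\ne\theta'$, apply Lemma~\ref{lem:dioph}, with a power of $D$ in place of $D$, to the matrix formed by the rows of $\theta-1$ and $\theta'-1$. Its kernel is the intersection of two distinct subspaces of dimension $k+1$, and so has dimension at most $k$.

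We obtain a constant $b\ge1$, independent of $c_k$, with the following property. If $\eps\le D^{-b}$, then the fibres of $\cS'\to Y$ have at most $D^b$ points, and they have at most one point outside $\cE_{k-1}(D^b,D^b\eps)$. Choose
\[
c_k=b+(b+2N)c_{k-1}.
\]
The inductive hypothesis, with $D^{b+2N}$ in place of $D$, shows that $\cE_{k-1}(D^b,D^b\eps)$ has mass $O(D^{-b-2N})$. Hence every measurable set $\cS''\subset\cS'$, with image $Y''\subset Y$, satisfies
\begin{equation}\label{eq:unfold}
\norm f_{\cS''}^2\le\mu_\psi(Y'')+O(D^{-2N}).
\end{equation}

\emph{Step 2: one prime.} Let $\cQ$ be the set of primes in $\cP\cap[Q,2Q]$ that split completely in $E$. By Chebotarev's theorem $\#\cQ\gg Q/\log Q$. Let $p\in\cQ$, and let $v$ be the chosen place of $F$ over $p$. The $[E:F]$ places of $E$ over $v$ turn a marking $\theta$ into $[E:F]$ orthogonal involutions of $V_p$, none of them $\pm1$. This is the setting of Corollary~\ref{cor:leak}. Since $p>D$, all points of $\cS$ are totally split at $p$. Let $\cN_p$ and $\partial_p$ be the sets that the corollary attaches to $\cS$.

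A step at $p$ does not change $x$ or $\theta$. It multiplies $\den_L(\theta)$ by at most $p^2$, and $\hgt$ by at most $p$. So all points within two steps of $\cS$ lie in $\cS'$, where $f$ is square-integrable.

A step between totally split points does not change $\den_L(\theta)$ at all. It can therefore leave $\cS$ only by violating the bound on $\hgt$. Thus $\hgt\ge D_1/2Q$ on $\partial_p$. By \eqref{eq:unfold} and Theorem~\ref{thm:cusp}, $\norm f_{\partial_p}^2\ll D^{-2N}$. Since $d\ll D^{2N-4}$, Corollary~\ref{cor:leak} gives
\begin{equation}\label{eq:oneprime}
\norm f_\cS^2\ll\norm f_{\cN_p}^2+D^{-4}.
\end{equation}

\emph{Step 3: many primes.} A point of $\cN_p$ is not totally split at $p$, but it is totally split at every other prime of $\cQ$. So the sets $\cN_p$ are pairwise disjoint, and \eqref{eq:unfold} gives
\[
\sum_{p\in\cQ}\norm f_{\cN_p}^2\le\norm f_{\cS'}^2\ll1 .
\]
Averaging \eqref{eq:oneprime} over $\cQ$, we conclude that $\norm f_\cS^2\ll Q^{-1}\log Q+D^{-4}\ll D^{-1}$.
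\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tubes}]
Take $c=b_0(1+c_{n-1})$. We may assume that $D$ is large in terms of $\Omega$. For $x\in\Omega(D)$, apply Lemma~\ref{lem:dioph} to the linear form $\ip a\cdot$, viewed as a matrix with one row. It shows that
\[
\Gamma x\in\cE_{n-1}\bigl(D^{b_0},D^{-b_0c_{n-1}}\bigr).
\]
By Proposition~\ref{prop:induction} this set has mass $O(D^{-b_0})=O(D^{-1})$.
\end{proof}

\end{document}
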